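# The scaling limit of the minimal spanning tree of a critical cluster on random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give i.i.d. labels to the edges of a critical Boltzmann planar map and study the minimal spanning tree inside a critical percolation cluster of perimeter $n$. The tree distances between boundary points, divided by $n^\theta$, converge in law to those of a random real tree. The limit is the same for all bipartite models with bounded face degrees and no digons. The exponent $\theta$ is given by the principal eigenvalue of an explicit operator.

## 1. Introduction

The minimal spanning tree (MST) of a graph with i.i.d. edge labels is shaped by percolation near its critical point. On the complete graph, Addario-Berry, Broutin, Goldschmidt and Miermont [ABGM17] proved that this tree, with its own graph distance, has a scaling limit. In the plane, Garban, Pete and Schramm [GPS18], following [ABNW99], constructed the limit of the branches as curves. Their theorem does not give the lengths of the branches, whose exponent is estimated numerically at $1.22$ [WW03]. We obtain a limit for the intrinsic distances in another two-dimensional setting, the critical clusters of random planar maps.

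**Boltzmann maps.** Let $(q_k)_{k\ge2}$ be non-negative weights with finite support. We assume them critical, meaning that
$$\varphi(R)=R-\sum_k\binom{2k-1}{k}q_kR^k$$
has maximum $1$ on $\mathbb R_+$, attained at a point $Z$. Quadrangulations correspond to $q_2=1/12$. A rooted bipartite planar map $m$ has weight $q(m)=\prod_f q_{\deg(f)/2}$, where the root face is omitted. The contour of the root face is the *boundary* of $m$, and its length is the *perimeter*. The total weight of maps of perimeter $2k$ is
$$W(2k)=\binom{2k}k\int_0^ZR^k\varphi'(R)\,dR,\tag{1}$$
and this sum stays finite when each map is also weighted by its number of edges; see [BBG12, Section 3]. Set $W(\ell)=0$ for odd $\ell$, and $b=2\sqrt Z$.

**Critical clusters.** Give the edges independent uniform labels in $[0,1]$. The bond percolation threshold [AC15, CR20] can be written as
$$p_c=\frac1{1+v_c},\qquad \frac1{v_c}=\sum_\ell(\ell+1)W(\ell)\,b^{-\ell-2}.$$
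It equals $1/3$ for quadrangulations. Condition the cluster of the root vertex, formed by the edges with label at most $p_c$, to have perimeter $n$. Let $d_n(i,j)$ be the distance in the MST between its $i$-th and $j$-th boundary corners.

**The exponent.** For $\mu\ge0$ and $u\ge4\mu^3/27$, let $s_\mu(u)$ be the root of $s^3-\mu s^2+u=0$ in the closed first quadrant. Consider the Markov process on $[4/27,\infty)$ with transition density
$$p_\tau(u_0,u)=\frac{(1-e^{-\tau})\operatorname{Im}s^2}{\pi\,|s^3-e^{-\tau}s^2+e^{-3\tau}u_0|^2},\qquad s=s_1(u).\tag{2}$$
Let $\xi$ be a pair of independent copies of this process. Let $T,T'$ be the positive solutions of $T^3+T^2=u$ and $T'^3+T'^2=u'$, and define
$$V(u,u')=2\,\frac{T^2-T'^2}{u-u'},\qquad Q_\tau\phi(\xi_0)=\mathbb E\Big[\phi(\xi_\tau)\,e^{\int_0^\tau V(\xi_t)dt}\Big],\qquad\lambda=\lim_{\tau\to\infty}\frac{\log\|Q_\tau1\|_\infty}\tau.$$

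**Theorem 1.** *Let $\theta=(1+\lambda)/3$. There is a constant $C_q>0$ such that, as $n\to\infty$ along even integers,*
$$\Big(C_q\,n^{-\theta}d_n(\lfloor sn\rfloor,\lfloor tn\rfloor)\Big)_{s,t\in[0,1)}\longrightarrow\big(\mathbf d(s,t)\big)_{s,t\in[0,1)}$$
*in finite-dimensional distributions. The law of $\mathbf d$ does not depend on $q$, and $0<\mathbf d(s,t)<\infty$ a.s. for $s\ne t$. With the same normalization, the subtree spanned by the boundary, equipped with the uniform measure on boundary corners, converges in law to a random real tree for the Gromov–Prokhorov topology.*

We do not know a closed form for the exponent. The appendix shows that
$$0.519<3-\frac{9\sqrt3}{2\pi}\le\theta\le\frac35 .$$
The theorem concerns the subtree spanned by the boundary of one cluster. We do not prove Gromov–Hausdorff convergence, nor convergence of the MST of the whole map.

The boundaries of critical clusters on random triangulations were studied by Curien and Kortchemski [CK15], and the clusters themselves in [BCM19, CR20]. The decomposition of Section 2 is close to the island decompositions of the last two papers. On the triangular lattice, the scaling limit of the chemical distance in critical clusters was recently obtained in [DMMY26]. That distance depends on a single percolation configuration, whereas MST distances involve all subcritical parameters at once.

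Our proof deletes the edges in decreasing order of their labels. The boundary then splits recursively, somewhat as in the laminations of Curien and Le Gall [CLG11], but it also grows between two splits. The main point is that this evolution can be solved with Biane's description of free Brownian motion [Bia97, Bia98]. Free convolution was related to Potts boundary conditions in [ANW16], and its critical time for a singular edge appears in [CKLW18].

**Organization of the paper.** Section 2 encodes the tree by a branching process. Section 3 expresses mean distances through two independent Markov processes. Section 4 studies both objects near $p_c$, and Theorem 1 is proved in Section 5. The appendix treats the semigroup $Q$. We write $\lesssim$ and $\asymp$ for bounds up to multiplicative constants.

## 2. Cutting down a percolation cluster

For a *level* $v\ge0$, set $p_v=1/(1+v)$ and call an edge *$v$-open* if its label is at most $p_v$. A *$v$-disk* is a labelled map whose boundary edges are all $v$-open. On $v$-disks of perimeter $\ell$, take $p_v^{-\ell}q(m)$ times Lebesgue measure on the labels. The total mass is
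$$c_v(\ell)=\sum_m q(m)(1+v)^{\mathrm{br}(m)},$$
where $\mathrm{br}(m)$ counts the *bridges*, the edges with both sides on the boundary. A *random $v$-disk* has the normalized law.

Mark $k\ge1$ boundary corners, the first being the root. They divide the boundary into arcs of lengths $\mathbf i=(i_1,\dots,i_k)$, possibly zero. We call $\mathbf i$ the *type* and write $|\mathbf i|=\sum i_j$.

Now raise the level $w$, starting from $v$. As long as the marked vertices lie in one $w$-open cluster, this cluster and the contents of its inner faces form a marked $w$-disk. Unless the marked vertices coincide, there is a last such level. At that level, a bridge separating the marks has label exactly $p_w$. We *cut* this bridge, mark the two corners it leaves, and continue in each of the two *pieces*. Each piece has at most $k$ marks.

The MST path between two vertices of an open cluster stays in the cluster and depends only on it. Hence the edges that are eventually cut are exactly those of the subtree spanned by the marks.

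**Proposition 2.** *For $v<w$ there are numbers $S_{v,w}(i,i')\ge0$, vanishing unless $i\equiv i'\pmod 2$, such that the following holds for a random $v$-disk of type $\mathbf i$.*

*(a) The probability that no cut occurs before $w$ and that the type at level $w$ is $\mathbf i'$ equals*
$$\frac{c_w(|\mathbf i'|)}{c_v(|\mathbf i|)}\prod_jS_{v,w}(i_j,i_j').\tag{3}$$
*Given this event, the disk at level $w$ is a random $w$-disk.*

*(b) Prescribe the type $\mathbf i'$ just before the first cut, and the positions of the two sides of the cut edge on two distinct arcs. This determines the perimeters $\ell_1,\ell_2$ of the pieces. The probability of such a first cut, at a level in $dw$, is*
$$\frac{c_w(\ell_1)c_w(\ell_2)}{c_v(|\mathbf i|)}\prod_jS_{v,w}(i_j,i_j')\,dw.\tag{4}$$
*Given these data, the pieces are independent random $w$-disks.*

*Proof.* Suppose that the marks lie in one $w$-open cluster. Open the map along the outer contour of this cluster and at the marked corners. What lies outside the contour falls into $k$ *strips*.

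A strip is a bipartite map whose boundary consists of an outer path of length $i$ and a self-avoiding inner path of length $i'$. The two paths may share edges. The edges off the inner path carry labels subject to two conditions: those on the outer path are $v$-open, and those touching the inner path are not $w$-open. Conversely, gluing any such strips along the arcs of any marked $w$-disk gives a configuration of the required kind.

Face weights and label conditions factorize. So (a) holds with $S_{v,w}(i,i')$ equal to $p_v^{-i}p_w^{i'}$ times the mass of the strips. For (b), require in addition that the $w$-disk has a prescribed bridge with label in $dp_w$. Removing it leaves two arbitrary $w$-disks, and $p_w^{-2}|dp_w|=dw$. ∎

By (a) with $v=0$ and $k=1$, the filled cluster of Theorem 1 is a random $v_c$-disk of perimeter $n$.

## 3. From clusters to two independent Markov processes

### a) Definitions

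By (1), the numbers $W(\ell)$ are the moments of a mixture $\nu$ of arcsine laws, with density
$$\int_{x^2/4}^Z\frac{\varphi'(R)\,dR}{\pi\sqrt{4R-x^2}}=(b^2-x^2)^{3/2}M(x).$$
Here $M$ is a polynomial, positive on $[-b,b]$. Let $G(\omega)=\int\nu(dx)/(\omega-x)$. Then $G(b+y^2)$ extends analytically near $y=0$, and
$$G(b+y^2)=G(b)-y^2/v_c+\kappa y^3+O(y^4),\qquad\kappa>0.\tag{5}$$

We use the following results of [Bia97]. Let $\nu_v$ be the free convolution of $\nu$ with the semicircle law of variance $v$. Put
$$F_v(\omega)=\omega+vG(\omega),\qquad\Omega_v=\Big\{\omega\notin[-b,b]:v\int\frac{\nu(dx)}{|\omega-x|^2}<1\Big\}.$$
The support of $\nu_v$ is an interval $[-r_v,r_v]$, and $F_v$ maps $\Omega_v$ conformally onto its complement. The Cauchy transform of $\nu_v$ satisfies $G_v\circ F_v=G$. The inverse of $F_v$ has continuous boundary values $\omega_v(x)$ from above, and $\nu_v$ has density $\rho_v=\operatorname{Im}\omega_v/(\pi v)$ for $v>0$. We set
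$$b_v=\omega_v(r_v),\qquad J_v(x)=-2\operatorname{Re}G_v(x+i0)=\tfrac2v\big(\operatorname{Re}\omega_v(x)-x\big).$$

For $v>v_c$ we have $b_v>b$. The only zeros of $F_v'$ on $\partial\Omega_v$ are then the simple zeros $\pm b_v$, since $|vG'|<1$ at the other boundary points. Consequently $J_v(x)$ and $\rho_v(x)^2$ extend analytically in $(v,x)$ to a neighbourhood of the support.

Following [Bia98], let $(X_v)_{v\ge0}$ be the Markov process with marginals $\nu_v$ such that, for $v<w$ and $\omega\in\Omega_w$,
$$\mathbb E\Big[\frac1{F_w(\omega)-X_w}\,\Big|\,X_v\Big]=\frac1{F_v(\omega)-X_v}.\tag{6}$$
For $w>v_c$, Stieltjes inversion gives the joint density of $(X_v,X_w)$ at $(y,x)$:
$$\frac{(w-v)\rho_v(y)\rho_w(x)}{|\zeta-y|^2},\qquad\zeta=F_v(\omega_w(x))=x-(w-v)G_w(x+i0).\tag{7}$$
Let $Y$ be an independent copy of $X$. We write $f[x,y]$ and $f[x,y,z]$ for divided differences.

### b) Strips as conditional expectations

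**Lemma 3.** *We have $c_w(\ell)=\mathbb E[X_w^\ell]$. For $v<w$ and $w>v_c$,*
$$\sum_{i'}S_{v,w}(i,i')\,x^{i'}=\mathbb E[X_v^i\mid X_w=x],\tag{8}$$
*and this series has radius of convergence larger than $r_w$.*

*Proof.* Let $c_{v,w}(i,j)$ be the weight of maps of type $(i,j)$ whose first arc is $v$-open and whose second arc is $w$-open, multiplied by $p_v^{-i}p_w^{-j}$. A bridge with both sides on the second arc contributes $1+w$, and any other bridge contributes $1+v$.

Write $1+w=(1+v)+(w-v)$ and call a bridge *special* when the second term is chosen. Remove the outermost special bridges, together with the maps they carry. This leaves a map of type $(i,k)$, and a sequence of removed maps at each of the $k+1$ corners of its second arc. With $\widetilde G_w(z)=\sum_\ell c_w(\ell)z^{-\ell-1}$, we get
$$\sum_jc_{v,w}(i,j)z^{-j-1}=\sum_kc_v(i+k)\big(z-(w-v)\widetilde G_w(z)\big)^{-k-1}.$$
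For $v=i=0$ this reads $\widetilde G_w=G(z-w\widetilde G_w)$, so $\widetilde G_w=G_w$. The general case and (6) then give $c_{v,w}(i,j)=\mathbb E[X_v^iX_w^j]$.

The second arc is $w$-open exactly when its strip is trivial. Thus $c_{v,w}(i,j)=\sum_{i'}S_{v,w}(i,i')c_w(i'+j)$. By positivity the series in (8) converges in $L^1(\nu_w)$. Both sides of (8) have the same integrals against polynomials, which proves the identity.

For large real $z$, formula (7) and partial fractions give
$$\mathbb E\Big[\frac1{z-X_v}\,\Big|\,X_w=x\Big]=\frac{z+(w-v)G_v(z)-x}{(z-\zeta)(z-\bar\zeta)}.\tag{9}$$
Expanding in $1/z$ shows that (8) is a polynomial in $x$, $J_w(x)$ and $\rho_w(x)^2$. It is therefore analytic at $r_w$, and Pringsheim's theorem gives the last claim. ∎

We record two consequences of (9). First, $x+wJ_w(x)=\mathbb E[X_0\mid X_w=x]$ is an odd power series with non-negative coefficients.

Second, expanding to first order in $w-v$ shows that $X$, run backwards on $(v_c,\infty)$, has generator
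$$L_wf(x)=\int f[x,x,z]\,\nu_w(dz)+J_w(x)f'(x).$$
This holds for polynomials, and the associated martingale property extends to $C^2$ functions by approximation.

### c) Estimates near the edge

For $v\ge v_c$, set $\mu=\mu_v=v/v_c-1$, $\bar\mu=\min(\mu,1)$ and $\gamma=(v_c\kappa)^{-2}$. By (5), $b_v=b+\gamma(2\mu/3+O(\mu^2))^2$. With $z_v=r_v+4\gamma\mu^3/27$, it follows that
$$F_v(b+\gamma s^2)=z_v+\gamma(s^3-\mu s^2)+O(\mu^4+|s|^4).\tag{10}$$
Define $u_v(x)=(z_v-x)/\gamma$ and $e_v(x)=1-|x|/r_v$.

By symmetry we may identify $(x,y)$ with $(-x,-y)$. Taking $x+y\ge0$, we use the coordinates and the potential
$$\xi=\mu^{-3}\big(u_v(x),u_v(y)\big),\qquad V_\mu(\xi)=2v_c\,\mu\,J_v[x,y].$$
We write $|\xi|$ for the larger coordinate.

**Lemma 4.**

*(a) For $\mu\le1$, we have $\omega_v(x)=b+\gamma s^2$ with $s=s_\mu(u)+O(u^{1/2})$ and $u=u_v(x)$.*

*(b) Uniformly in $v\ge v_c$, we have $\rho_v\asymp r_v^{-1}e_v^{1/2}(\bar\mu^3+e_v)^{1/6}$.*

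*(c) For $v$ bounded away from $v_c$, we have $J_v[x,y]=-1/v+O(v^{-2})$. For small $\mu>0$, we have $V_\mu\le2$ and $|V_\mu(\xi)|\lesssim|\xi|^{-1/3}$.*

*Proof.* (a) We may assume that $u$ is small, and we choose $s$ in the first quadrant. For large $C$, (10) gives $|F_v-z_v|>\gamma u$ on the arc $|s|=Cu^{1/3}$. Following $\omega_v$ continuously from $r_v$ to $x$, we deduce $|s|\le Cu^{1/3}$. Hence $s^3-\mu s^2+u=O(u^{4/3})$. The negative root of this cubic is at distance $\gtrsim u^{1/3}$ from $s$. The nearer of the other two roots is $s_\mu(u)$, which is therefore at distance $O(u^{1/2})$.

(b) Let $\mu$ be small, and fix a small $\delta>0$. When $u$ is small and $u\ge(4/27+\delta)\mu^3$, part (a) gives $\rho_v\asymp u^{2/3}$. Closer to the edge, the function
$$s\mapsto\frac{F_v(b+\gamma\mu^2s^2)-z_v}{\gamma\mu^3}$$
converges analytically to $s^3-s^2$ near the simple critical point $2/3$. Local inversion gives $\rho_v\asymp(\mu e_v)^{1/2}$. Away from the edges, $\rho_v$ is continuous and positive.

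For $v$ in a compact subset of $(v_c,\infty)$, the function $\rho_v^2$ has simple zeros at the edges. As $v\to\infty$, we have $F_v(\sqrt v\,\omega)/\sqrt v=\omega+1/\omega+O(1/v)$ near the unit circle. These two facts give the remaining cases, and also the first claim of (c).

(c) By positivity of the coefficients, $J_v$ is convex on $[0,r_v]$ and $-1/v\le J_v[x,y]\le J_v'(r_v)$. Since $2\operatorname{Re}s_1(u)^2=1-T^2$, the local inversion above gives
$$2v_c\mu J_v'(r_v)\to V(\tfrac4{27},\tfrac4{27})=\tfrac43.$$
If $x,y$ have opposite signs, then $J_v[x,y]\le J_v(r_v)/r_v\le0$. If $0\le y\le x$ and $u_v(y)\ge\mu^3$, then (a) gives $J_v[x,y]\le J_v[r_v,y]\lesssim u_v(y)^{-1/3}$. Finally $\mu\lesssim|\xi|^{-1/3}$, which controls the negative part. ∎

Let $A_v(a)=\mathbb E|X_v|^a$. Part (b) yields
$$A_v(a)\asymp\frac{r_v^a}{(1+a)^{3/2}}\Big(\bar\mu^3+\frac1{1+a}\Big)^{1/6},\qquad\mathbb E\Big[\frac{|X_v|^a}{e_v(X_v)}\Big]\asymp(1+a)A_v(a).\tag{11}$$
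Summing, we find for even $\ell$ that
$$\sum_{a+a'=\ell-2}(1+a\wedge a')A_v(a)A_v(a')\lesssim r_v^{-2}c_v(\ell)\big(\ell^{1/3}+(\ell\bar\mu)^{1/2}\big).\tag{12}$$
For $f=x^i$ and $g=x^j$ with $i+j=\ell$, the left side dominates $\iint|f[x,y]g[x,y]|\,d\nu_v\,d\nu_v$.

Letting $\omega\to\pm b_w$ in (6), we also get
$$\mathbb E\Big[\frac1{r_w\mp X_w}\,\Big|\,X_v\Big]=\frac1{F_v(b_w)\mp X_v}\le\frac1{r_v\mp X_v}.\tag{13}$$
If $\mu_v$ is small and $\mu_w\ge2\mu_v$, then (10) and monotonicity give $F_v(b_w)-r_v\gtrsim r_w\bar\mu_w^3$.

### d) A formula for the mean distance

Let $\sigma_w(x)\ge0$ be bounded, measurable and even in $x$. Define $m_w(\ell)=\mathbb E[X_w^\ell\sigma_w(X_w)]/c_w(\ell)$ and
$$H_v=\int_v^\infty\sigma_w(X_w)\sigma_w(Y_w)\exp\Big(2\int_v^wJ_s[X_s,Y_s]\,ds\Big)dw.$$
Set $h_v^\sigma(x,y)=\mathbb E[H_v\mid X_v=x,Y_v=y]$, and write $h_v$ when $\sigma=1$.

**Proposition 5.** *Let $v>v_c$, $f=x^i$ and $g=x^j$. For a random $v$-disk of type $(i,j)$,*
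$$\mathbb E\sum_{\text{cuts}}m_w(\ell_1)m_w(\ell_2)=\frac1{c_v(i+j)}\iint f[x,y]\,g[x,y]\,h^\sigma_v(x,y)\,\nu_v(dx)\nu_v(dy).\tag{14}$$
*Here $w$ is the level of the cut and $\ell_1,\ell_2$ are the perimeters it creates. For $\sigma=1$, this is the mean MST distance between the marks.*

*Proof.* Call the double integral $D_v(f,g)$. We show that it satisfies the branching equation, and then iterate.

***The branching equation.*** Let $f_w(x)=\mathbb E[f(X_v)\mid X_w=x]$, and define $g_w$ similarly. These functions are smooth, and $\partial_wf_w=L_wf_w$ because $f_w(X_w)$ is a backward martingale. The rules for divided differences give
$$(L_wf)[x,y]=\big(L_w^x+L_w^y+J_w[x,y]\big)f[x,y],$$
$$L_w(fg)=fL_wg+gL_wf+\int f[\cdot,z]\,g[\cdot,z]\,\nu_w(dz).$$
As in the usual Bakry–Émery computation, $\Psi_w=f_w[x,y]g_w[x,y]$ therefore satisfies
$$\big(L_w^x+L_w^y+2J_w[x,y]-\partial_w\big)\Psi_w=2\int f_w[x,y,z]\,g_w[x,y,z]\,\nu_w(dz).$$
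The variable $H_w$ depends only on the processes after time $w$, and
$$-\partial_wH_w=\sigma_w(X_w)\sigma_w(Y_w)+2J_w[X_w,Y_w]H_w.$$
Since $D_w(f_w,g_w)=\mathbb E[\Psi_w(X_w,Y_w)H_w]$, we obtain
$$-\frac d{dw}D_w(f_w,g_w)=\iint\Psi_w\,\sigma_w(x)\sigma_w(y)\,d\nu_w\,d\nu_w+2\int D_w\big(f_w[\cdot,z],g_w[\cdot,z]\big)\nu_w(dz).$$

Give a piece of type $(i',j')$ at level $w$ the *value* $D_w(x^{i'},x^{j'})/c_w(i'+j')$. Lemma 4(c) gives $h^\sigma_w\lesssim w\asymp r_w^2$ for $w\ge v$. By (12), the value of a piece is thus at most a constant times its perimeter, in absolute value.

Integrate the last display over $w\ge v$ and expand $f_w,g_w$ using (8). By (3) and dominated convergence, the boundary term at infinity vanishes. By (4), the initial value is then the expectation of the reward $m_w(\ell_1)m_w(\ell_2)$ of the first cut plus the values of its two pieces.

***Iteration.*** After $k$ generations, the remainder is bounded by a constant times the expected total perimeter of the pieces of generation $k$. These pieces are edge-disjoint, and they exist only if the initial disk has $N\ge k$ edges. The remainder is therefore $O(\mathbb E[N1_{N\ge k}])$, which tends to zero. ∎

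## 4. The near-critical window

### a) Growth of the functional

Proposition B.1 provides a bounded, continuous and positive $\chi$ with $Q_\tau\chi=e^{\lambda\tau}\chi$.

**Proposition 6.** *As $\mu\downarrow0$, the functions $\mu^\lambda h_v$ are uniformly bounded. In the coordinates $\xi$, they converge locally uniformly to $a_q\chi$ for some $a_q>0$.*

Let $R^\mu_\tau$ be the operator that runs $(X,Y)$ from parameter $\mu$ to $\mu e^\tau$ with weight $\exp(2\int J_s[X_s,Y_s]ds)$, written in the coordinates $\xi$. In logarithmic time its potential is $V_\mu$. We first compare it with $Q_\tau$.

**Lemma 7.** *For $\tau$ in a compact subset of $(0,\infty)$, there is $\eta>0$ such that*
$$|R^\mu_\tau\phi(\xi)-Q_\tau\phi(\xi)|\lesssim\mu^\eta\|\phi\|_\infty\qquad\text{whenever }|\xi|\le\mu^{-\eta}.$$

*Proof.* Let $(t_i)$ be an independent unit Poisson process on $[0,\tau]$. Then
$$Q_\tau\phi=e^\tau\,\mathbb E\Big[\phi(\xi_\tau)\prod_iV(\xi_{t_i})\Big],$$
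and $R^\mu_\tau$ has the same expansion. The products are bounded in $L^2$.

Take $a$ small and $|\xi|\le a^{-1/2}$. Call a configuration *good* if:

- there are at most $\log(1/a)$ Poisson points;
- all gaps between $0$, the $t_i$ and $\tau$ exceed $a$;
- at the times $t_i$ and $\tau$, both coordinates lie in $[4/27+a^6,1/a]$ and differ by at least $a^6$.

By (17) in the appendix, the limiting configuration is good with probability $1-O(a^{1/4})$. On good configurations, (7), (10) and Lemma 4(a) show that the ratio of corresponding transition densities is $1+O(\mu^{1/2}a^{-C})$. The potentials differ by $O(\mu^{1/2}a^{-C})$. Choose for $a$ a small power of $\mu$, and apply Cauchy–Schwarz on the remaining configurations. ∎

*Proof of Proposition 6.* Fix a small $\mu_0$. Let $\psi_k$ be $\mu^\lambda h_v$ at $\mu_k=\mu_0e^{-k}$, extended by zero to $[4/27,\infty)^2$. Put $B_k=1+\max_{m\le k}\|\psi_m\|_\infty$. The Markov property gives
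$$\psi_k=e^{-\lambda}R_1^{\mu_k}\psi_{k-1}+O(e^{-k}).$$

***Distant starting points.*** For each of the two edges, apply (13) to the coordinate farther from it. After a logarithmic time $\tau$, this gives $\mathbb E[|\xi_\tau|^{-1}]\lesssim e^{3\tau}/|\xi_0|$. Lemma 4(c) then implies
$$R^{\mu_k}_\tau1(\xi)\le1+Ce^{C\tau}|\xi|^{-1/3},\qquad\tau\le k.$$
Take for $\tau$ the integer part of a small multiple of $k$. Since $\lambda>0$, we obtain $\psi_k(\xi)\lesssim e^{-ck}B_{k-1}$ for $|\xi|\ge e^{\eta k/2}$.

***Convergence.*** Let $E_k=\psi_k-e^{-\lambda}Q_1\psi_{k-1}$. Lemma 7 controls $E_k$ when $|\xi|\le e^{\eta k}$. For larger $|\xi|$, both terms are small by the previous step and (17). Hence $\|E_k\|_\infty\lesssim e^{-ck}B_{k-1}$. Now
$$\psi_k=e^{-\lambda k}Q_k\psi_0+\sum_{m=1}^ke^{-\lambda(k-m)}Q_{k-m}E_m.$$
By Proposition B.1 and Gronwall's lemma, $(B_k)$ is bounded. The same formula then shows that $\psi_k\to a_q\chi$ uniformly and exponentially fast, for some $a_q\ge0$.

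Every small $\mu$ equals $\mu_ke^{-\tau}$ with $\tau\in[1,2]$. One more application of Lemma 7 gives the boundedness and the convergence along all $\mu$.

***Positivity.*** Let $K$ be a compact square. By Proposition B.1, $e^{-\lambda m}Q_m1_K\ge2c_0>0$ on $K$ for all large $m$. For each such $m$, Lemma 7 gives $\inf_K\psi_{k+m}\ge c_0\inf_K\psi_k>0$ for large $k$. As $m$ is arbitrary, $\psi_k$ cannot decay exponentially. Thus $a_q>0$. ∎

### b) Convergence of the cuts

Let $n\to\infty$ and $\varepsilon=(r_{v_c}/\gamma n)^{1/3}$. From now on, *time* $t$ means the level $v(t)=v_c(1+t\varepsilon)$, and lengths are divided by $n$. Let $\mathcal E_k=[0,\infty)^k\setminus\{0\}$.

**Proposition 8.** *Start from a random $v_c$-disk whose rescaled type tends to $\mathbf x\in\mathcal E_k$. For each $A>0$, the genealogy, times and positions of the cuts before time $A$ converge in law, jointly with the types of the pieces at time $A$. The limit does not depend on $q$, has finitely many cuts, and has pieces of positive perimeter. Moreover, the probability of a cut before time $\delta$ is $O(\delta)$.*

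*Proof.* We first show that the transitions (3) and (4) converge whenever the starting time tends to some $t\ge0$ and the starting type tends to a point of $\mathcal E_k$. Let $v$ be the starting level and $w=v(t')$, with $t'>t$.

***Partition functions.*** Define
$$\varrho_t(u)=\frac1\pi\operatorname{Im}s_t(u)^2,\qquad\mathfrak c_t(y)=\int_{4t^3/27}^\infty e^{-uy}\varrho_t(u)\,du.$$
Substitute $x=z_v-\gamma\varepsilon^3u$ and account for both edges. Lemma 4 and dominated convergence give, for even $\ell$ with $\ell/n\to y>0$,
$$z_v^{-\ell}c_v(\ell)\sim\frac{2\gamma^2\varepsilon^5}{v_c}\,\mathfrak c_t(y).\tag{15}$$

***Strips.*** Suppose $i/n\to y\ge0$, and put mass $z_v^{-i}S_{v,w}(i,i')z_w^{i'}$ at each point $i'/n$. By (7) and (8), the Laplace transform of this measure at $u>4t'^3/27$ converges to
$$\int e^{-yu_0}\frac{(t'-t)\,\varrho_t(u_0)}{|s^3-ts^2+u_0|^2}\,du_0,\qquad s=s_{t'}(u).$$
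Indeed, the rescaled integrands are $O((1+u_0)^{-4/3})$. By the continuity theorem for Laplace transforms, the measures converge vaguely on $[0,\infty)$. Together with (15), this gives vague convergence of (3) on $\mathcal E_k$.

***No loss of mass.*** Let $f_j=\mathbb E[X_v^{i_j}\mid X_w=\cdot\,]$, and say that $i_1$ is the longest arc. The total mass of (3) is $\int\prod_jf_j\,d\nu_w/c_v(|\mathbf i|)$. The region $e_w>L\varepsilon^3$ contributes at most
$$\frac{r_v^{|\mathbf i|-i_1}}{c_v(|\mathbf i|)}\,\mathbb E\big[|X_v|^{i_1};\,e_w(X_w)>L\varepsilon^3\big].$$
Under the law tilted by $|X_v|^{i_1}$, the variable $e_v(X_v)/\varepsilon^3$ is tight. So is $e_w(X_w)/\varepsilon^3$, because the forward transition densities converge to probability densities. By (11), the contribution is therefore small for large $L$. By Fubini, the total mass converges to that of the vague limit. Hence (3) converges weakly.

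***The first cut.*** The same computation, using the second part of (11) and (13), gives
$$\mathbb E\big[|\mathbf i'|;\text{ no cut before }w\big]\lesssim\frac{r_v^{|\mathbf i|-i_1}}{c_v(|\mathbf i|)}\,\mathbb E\Big[\frac{|X_v|^{i_1}}{e_w(X_w)}\Big]\lesssim n,$$
uniformly in $t'\le A$. By (12), a piece of perimeter $\ell$ is cut at rate $O(1+\sqrt{\ell/n})$ per unit of rescaled time. These rates are therefore uniformly integrable under (3). In particular, the last claim of the proposition holds.

By (15), the rate of cuts at given positions converges to the density
$$\frac{\mathfrak c_{t'}(y_1)\,\mathfrak c_{t'}(y_2)}{\mathfrak c_{t'}(y_1+y_2)},$$
where $y_1,y_2$ are the rescaled perimeters of the pieces. The prefactor is $(n\gamma\varepsilon^3/r_{v_c})^2=1$, once parity is taken into account. By (11), cuts with $y_1\wedge y_2\le\delta$ have rate $O(\delta^{1/3})$. Dominated convergence in $t'$ now shows that (4) converges weakly.

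***Iteration.*** It follows that any fixed number of generations converges. It remains to show that the number of cuts is tight. With probability $1-O(\delta)$ there is no cut before time $\delta$, and the type at that time is tight in $\mathcal E_k$. From there, apply (14) to each pair of marks with $\sigma_w=1_{w\le v(A)}$. Since $V_\mu\le2$, we have $h^\sigma\lesssim\varepsilon$. By (12), the mean number of cuts is bounded for types in a compact set. ∎

## 5. Proof of the main result

### a) Moments

**Lemma 9 (First moment).** *Consider a random disk at time $t>0$ whose rescaled type tends to $(x_1,x_2)\in\mathcal E_2$. If $d$ is the distance between its marks, then*
$$\frac{v_c}{a_q}\,\varepsilon^{1+\lambda}\,\mathbb E[d]\to\frac{t^{-\lambda}}{\mathfrak c_t(x_1+x_2)}\iint\prod_{j=1,2}\frac{e^{-x_ju}-e^{-x_ju'}}{u'-u}\;\chi\Big(\frac u{t^3},\frac{u'}{t^3}\Big)\varrho_t(u)\varrho_t(u')\,du\,du'.$$

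*Proof.* Use (14), (15) and Proposition 6. When $x,y$ have the same sign and $u\le u'$, the rescaled integrand is dominated by the integrable function $Ce^{-cu}(1+u'-u)^{-2}(uu')^{2/3}$. When they have opposite signs, $|f[x,y]g[x,y]|\le4\max(|x|,|y|)^{i+j-2}$. This region contributes $O(\varepsilon^{-\lambda})$ to the mean, which is negligible. ∎

Note that $\varepsilon^{-1-\lambda}$ is a constant multiple of $n^\theta$. We define $C_q$ by $C_qn^{-\theta}=v_c\varepsilon^{1+\lambda}/a_q$.

**Lemma 10 (Second moment).** *Start at time $\delta>0$ with a rescaled type in a compact subset of $\mathcal E_2$. For $A\ge\delta$, let $\Sigma_A$ be the sum, over the pieces at time $A$, of the squared distance between their marks. Then*
$$\limsup_nn^{-2\theta}\,\mathbb E[\Sigma_A]\le CA^{1-2\lambda},$$
*where $C$ does not depend on $A$.*

*Proof.* At a cut, the distance splits as $1+d_1+d_2$. Telescoping gives
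$$\Sigma_A\le2\sum_{\text{cuts after time }A}(1+d_1)(1+d_2).$$
Given the cut, $d_1$ and $d_2$ are independent. By (14), (12) and Proposition 6, a piece of perimeter $\ell$ at level $w$ satisfies
$$1+\mathbb E[d]\lesssim\bar\mu_w^{-1-\lambda}(1+\ell\bar\mu_w^3).$$
By (11), the right side is $\lesssim m_w(\ell)$ for the choice
$$\sigma_w=\bar\mu_w^{-1-\lambda}\beta_w,\qquad\beta_w=1+\bar\mu_w^3/e_w.$$
We set $\sigma_w=0$ for $w<v(A)$ and apply Proposition 5 to bounded truncations of $\sigma$.

Let $v=v(\delta)$. By (13) and the estimate following it, $\mathbb E[\beta_w(X_w)\mid X_v]\lesssim\beta_v(X_v)$. By Lemma 4(c), the exponential weight is at most $C(\bar\mu_w/\mu_v)^2w^{-2}$. Since $\lambda>1/2$, we get
$$h_v^\sigma(x,y)\lesssim\beta_v(x)\beta_v(y)\,\varepsilon^{-2}\int_{v(A)}^\infty\bar\mu_w^{-2\lambda}\frac{dw}{w^2}\lesssim\beta_v(x)\beta_v(y)\,\varepsilon^{-1-2\lambda}A^{1-2\lambda}.$$
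By (11) and (12), the integration in (14) contributes a further factor $O(\varepsilon^{-1})$. ∎

### b) Proof of Theorem 1

***Convergence.*** Start at time $0$ with a rescaled type tending to $\mathbf x\in\mathcal E_k$. Let $\mathcal F_A$ record the cuts before time $A$ and the types at time $A$. The distance $d$ between two marks is the sum of the distances inside the pieces on their path, plus a tight number of cut edges.

By Proposition 8 and Lemma 9, the variables $C_qn^{-\theta}\mathbb E[d\mid\mathcal F_A]$ converge in law, jointly for all pairs of marks. Their limit does not depend on $q$.

The pieces are independent given $\mathcal F_A$, so $\operatorname{Var}(d\mid\mathcal F_A)\le\mathbb E[\Sigma_A\mid\mathcal F_A]$. Outside an event of small probability, there is no cut before time $\delta$ and the type at that time lies in a compact set. Lemma 10 then gives, for every $\eta>0$,
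$$\lim_{A\to\infty}\limsup_n\mathbb P\big(|d-\mathbb E[d\mid\mathcal F_A]|>\eta n^\theta\big)=0.$$
The laws of the rescaled distance matrices thus form a Cauchy sequence for the Prokhorov metric. Their limit does not depend on $q$.

For two marks, call the limit $\mathfrak d(\mathbf x)$. Its law is continuous on $\mathcal E_2$, since convergence holds along every approximating sequence of types. Taking the first arc empty shows that $\mathfrak d(0,1)=0$.

***Positivity.*** Start from $\mathbf x=(1,1)$. In the proof of Proposition 8, the limiting strip measure for $t=0$, $t'=1$ has a positive Laplace transform. Its square is integrable against the infinite measure $\varrho_1(u)du$, so the transform is not constant. Hence the limit of (3) charges $(0,\infty)^2$. On that set Lemma 9 gives a positive mean, and Lemma 10 gives a bounded second moment. Therefore $\mathbb P(\mathfrak d(1,1)>0)>0$.

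By continuity, there is a continuous $\psi\ge0$, compactly supported in $(0,\infty)^3$, such that
$$I=\iint\mathbb E\big[\psi(x_1,x_2,\mathfrak d(x_1,x_2))\big](x_1+x_2)^{-5/3}dx_1dx_2>0.$$
Now take a random $v_c$-disk with two arcs of order $n$. For a bridge $e$ separating the marks, let $(i_e,j_e)$ be the type of the part containing the first mark, and $d_e$ the distance across that part. Define
$$N_\delta=(\delta n)^{-1/3}\sum_e\psi\Big(\frac{i_e}{\delta n},\frac{j_e}{\delta n},\frac{C_qd_e}{(\delta n)^\theta}\Big).$$
Removing one or two prescribed bridges leaves independent $v_c$-disks, with a factor $1+v_c$ per bridge. Moreover, $c_{v_c}(\ell)\sim Cr_{v_c}^\ell\ell^{-5/3}$ by (15). Letting first $n\to\infty$, and then $\delta\to0$ and $\delta'/\delta\to0$, we find
$$\mathbb E[N_\delta]\to C'I,\qquad\mathbb E[N_\delta^2]=O(1),\qquad\mathbb E[N_\delta N_{\delta'}]\to(C'I)^2,$$
for a constant $C'>0$. The second bound uses $\sum_{\ell\le C\delta n}\ell^{-2/3}\lesssim(\delta n)^{1/3}$. The third uses the uniform continuity of $\psi$, since the part at scale $\delta'$ changes the arguments at scale $\delta$ by $o(1)$.

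By Chebyshev's inequality, the average of $N_\delta$ over $K$ well separated scales is positive with probability $1-O(1/K)$. On that event, $d\ge c_Kn^\theta$ for some $c_K>0$. Hence $\mathbf d(s,t)>0$ almost surely.

***The limiting tree.*** We use the criterion of [GPW09]. Random metric measure spaces converge in law for the Gromov–Prokhorov topology if the distance matrices of finite i.i.d. samples converge in law and, for every $\eta>0$,
$$\lim_{\delta\to0}\limsup_n\mathbb P\big(\text{the }\eta\text{-ball around a sampled point has mass at most }\delta\big)=0.$$
The first condition follows from finite-dimensional convergence. By rotation invariance and Markov's inequality, the limsup in the second is at most
$$\frac1\delta\int_0^{2\delta}\mathbb P\big(\mathfrak d(t,1-t)\ge\eta\big)\,dt.$$
This tends to zero by continuity at $(0,1)$. The limit space inherits the four-point condition, so it spans a real tree. ∎

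## Appendix

### A. The limiting process

The map $s\mapsto s^3-s^2$ sends the region to the right of the curves $s_1$ and $\overline{s_1}$ conformally onto $\mathbb C\setminus(-\infty,-4/27]$. In this region $|\arg s|<\pi/3$, so $\operatorname{Im}s^2$ has the sign of $\operatorname{Im}s$. Nevanlinna's theorem therefore provides a probability kernel with
$$\int\frac{p_\tau(u_0,du)}{u+s^3-s^2}=\frac1{e^{-3\tau}u_0+s^3-e^{-\tau}s^2}.\tag{16}$$
Stieltjes inversion gives (2), and the semigroup property is immediate from (16). For bounded $\tau$, one coordinate $(u_\tau)$ of $\xi$ satisfies
$$\mathbb E\frac1{u_\tau}\lesssim\frac1{u_0},\qquad\mathbb P(u_\tau>L)\lesssim L^{-1/3}+\frac{u_0}L,\qquad p_\tau(u_0,u)\lesssim\frac1{\tau\sqrt{u-4/27}}.\tag{17}$$
The first two bounds follow from (16) at $s=1$ and $s=L^{1/3}$. For the third, bound the denominator of (2) using its imaginary part.

Letting $\tau\to\infty$ gives a stationary law $\alpha$ with $\int\alpha(du)/(u+s^3-s^2)=s^{-3}$. Write $\phi=\arg s_1(u)\in(0,\pi/3)$ and $c=\cos\phi$. Then
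$$T=\frac1{4c^2-1},\qquad|s_1|=2cT,\qquad\alpha(d\phi)=\frac{(8c^2+1)(1-c^2)}{\pi c^2}\,d\phi.$$
The principal value of $\int\alpha(du')/(u'-u)$ is $\operatorname{Re}s_1(u)^{-3}$. Jensen's inequality and symmetry give
$$\begin{aligned}\lambda\ge\iint V\,d\alpha\,d\alpha&=-4\int T^2\operatorname{Re}(s_1^{-3})\,d\alpha\\&=\frac1{2\pi}\int_0^{\pi/3}\Big(128c^4-240c^2+120-\frac5{c^2}-\frac3{c^4}\Big)d\phi=8-\frac{27\sqrt3}{2\pi}>\frac12.\end{aligned}$$

### B. The principal eigenvalue

**Proposition B.1.** *There are a bounded continuous $\chi>0$, a finite measure $\varpi$ equivalent to Lebesgue measure, and $c>0$ such that $Q_\tau\chi=e^{\lambda\tau}\chi$ and, for integers $k\ge0$,*
$$\|e^{-\lambda k}Q_k\phi-\varpi(\phi)\chi\|_\infty\lesssim e^{-ck}\|\phi\|_\infty.$$

*Proof.* Let $Q=Q_1$, acting on bounded Borel functions. Each $Q(\xi,\cdot)$ is equivalent to Lebesgue measure. It is continuous in $\xi$ for total variation, by Scheffé's lemma and the expansion used in Lemma 7. Thus $1_KQ$ is compact for compact $K$.

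Since $0\le V\lesssim|\xi|^{-1/3}$, (17) gives $Q1\le1+C|\xi|^{-1/3}$. So $\|1_{K^c}Q\|<e^\lambda$ for large $K$, and the essential spectral radius of $Q$ is smaller than its spectral radius $e^\lambda$.

For such a positive operator, the Krein–Rutman theorem [Nus81] gives a non-negative eigenfunction $\chi$ and a positive eigenfunctional $\varpi$ at $e^\lambda$. The function $\chi$ is then continuous and positive. The identity
$$\varpi=\varpi1_KQ\,(e^\lambda-1_{K^c}Q)^{-1}$$
and Dini's theorem show that $\varpi$ is a measure, equivalent to Lebesgue measure. We normalize so that $\varpi(\chi)=1$.

Suppose that $Q\phi=\zeta e^\lambda\phi$ with $|\zeta|=1$ and $\phi\ne0$. Integrating $e^\lambda|\phi|\le Q|\phi|$ against $\varpi$ forces equality almost everywhere. Hence $\phi$ has constant argument, and $\zeta=1$. Applying this to $\phi-\varpi(\phi)\chi$ shows that the eigenspace is a line. There is no Jordan block, because $\varpi(\chi)\ne0$. This proves the estimate.

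Finally, $Q_\tau$ commutes with $Q$, so it preserves the line spanned by $\chi$. The eigenvalue is multiplicative and locally bounded in $\tau$, and thus equals $e^{\lambda\tau}$. ∎

### C. An upper bound on the exponent

Put $a=1/T\in(0,3]$ and $K(a)=2a/(3+2a)$. Then
$$V=\frac2{1+T+T'-\frac{TT'}{T+T'}}\le\frac8{4+3T+3T'}\le K(a)+K(a').$$
The signed measure $(a-1)\alpha$ has transform $s^{-4}$, since $\operatorname{Im}s_1^{-4}=(a-1)\operatorname{Im}s_1^{-3}$. By (16), the stationary process therefore satisfies $\mathbb E[a_0-1\mid u_\tau]=e^{-\tau}(a_\tau-1)$. In reversed time, $a$ has drift $1-a$. For $g=a+19/6$, we have
$$\tfrac25g-Kg-(1-a)=\frac{4(1-a)^2}{15+10a}\ge0.$$
So $g\exp\int(K-\tfrac25)$ is a supermartingale in reversed time, and $\mathbb E_\alpha\exp\int_0^\tau K\lesssim e^{2\tau/5}$. Independence of the two coordinates and Proposition B.1 give $\lambda\le4/5$.
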